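\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Det}{\mathcal{D}\mathrm{et}\,}
\newcommand{\cc}{\operatorname{curl}\operatorname{curl}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sym}{\R^{2\times2}_{\mathrm{sym}}}

\begin{document}

\title[The Monge--Amp\`ere equation beyond $1/3$]{Very weak solutions to the two dimensional Monge--Amp\`ere equation beyond the exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

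\begin{abstract}
We prove that there is an exponent $\beta_0>1/3$ for which very weak $C^{1,\beta_0}$ solutions of the 2D Monge--Amp\`ere equation are dense among continuous functions. Flexibility was previously known for exponents below $1/3$. The main new tool is a corrugation along the rulings of a saddle, which makes the product of the deficit and the Hessian decrease at every stage. The same construction extends the Nash--Kuiper theorem for two dimensional domains in $\R^3$ to $C^{1,\beta_0}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be open and $v\in W^{1,2}_{loc}(\Omega)$. The \emph{very weak Hessian} of $v$, in the sense of Iwaniec \cite{Iw}, is the distribution
\[
\Det\nabla^2v:=-\tfrac12\cc(\nabla v\otimes\nabla v),\qquad\text{where }\ \cc F:=\partial_{22}F_{11}-2\partial_{12}F_{12}+\partial_{11}F_{22}.
\]
For smooth $v$ it equals $\det\nabla^2v$. This note concerns the H\"older regularity up to which the equation
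\begin{equation}\label{e:MA}
\Det\nabla^2v=f\quad\text{in }\mathcal D'(\Omega)
\end{equation}
is flexible, in the sense that its solutions are dense in $C^0(\bar\Omega)$.

Lewicka and Pakzad \cite{LP} adapted the Nash--Kuiper scheme \cite{Nash,Kuiper}, in the quantitative form of \cite{CDS}, and proved flexibility in $C^{1,\beta}$ for $\beta<1/7$. They also showed that it fails for $\beta>2/3$ when, for instance, $f=0$. Cao and Sz\'ekelyhidi \cite{CS} reached $\beta<1/5$ for $f\in L^p$, $p>5/4$, by diagonalising the deficit. Cao, Hirsch and Inauen \cite{CHI} then reached $\beta<1/3$ for $f\in L^p$, $p\ge3/2$. Much higher exponents are now available for vector valued versions of \eqref{e:MA} (see \cite{CHIL} and its references). For the scalar equation, however, \cite{CHI} has remained the best result; see the tables in \cite{IL}.

There is a reason why the progress stopped at $1/3$. If $f=-\cc A$, then \eqref{e:MA} follows from
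\begin{equation}\label{e:VK}
\tfrac12\nabla v\otimes\nabla v+\sym\nabla w=A .
\end{equation}
Suppose that an approximate solution of \eqref{e:VK} has a deficit of size $\delta$ and a Hessian of size $M$. A corrugation $u$ of frequency $\lambda$ which removes the deficit has a Hessian of size $\delta^{1/2}\lambda$. It leaves behind the error $u\nabla^2v$, of size $\delta^{1/2}M/\lambda$. Thus, even if one corrugation per stage is enough, the product of deficit and Hessian stays of size $\delta M$. On the other hand, a $C^{1,\beta}$ solution seen at length scale $\ell$ has $\delta M\sim\ell^{2\beta}\ell^{\beta-1}$, and this is constant exactly when $\beta=1/3$. The same value is the threshold in Onsager's conjecture for the Euler equations \cite{Isett}, so one might suspect that it is critical for \eqref{e:MA} as well. Our main result shows that it is not.

\begin{theorem}\label{t:main}
There is an absolute constant $\beta_0\in(\frac13,\frac12)$ with the following property. Let $\Omega\subset\R^2$ be open and bounded, and let $0<\beta\le\beta_0$. Assume that $f\in L^p(\Omega)$ with $p\ge\frac1{1-\beta}$ or, more generally, that
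\begin{equation}\label{e:f}
f=-\cc A\quad\text{for some }A\in C^{0,2\beta}(\bar\Omega,\Sym).
\end{equation}
Then for every $v^\flat\in C^0(\bar\Omega)$ and every $\eps>0$ there is a solution $v\in C^{1,\beta}(\bar\Omega)$ of \eqref{e:MA} with $\|v-v^\flat\|_0\le\eps$.
\end{theorem}

In particular, the exponent $1/3$ is attained for $p=3/2$ and exceeded for every $p>3/2$, and $\beta=\beta_0$ is allowed for every $f\in L^2$. Neither regularity nor simple connectedness of $\Omega$ is needed. Condition \eqref{e:f} cannot be weakened, because it is necessary for the existence of even one $C^{1,\beta}$ solution (Remark \ref{r:sharp}).

The proof rests on a stage which reduces $\delta M$ by a fixed factor. For a corrugation with crests parallel to a vector $t$, the only part of the error $u\nabla^2v$ which cannot be moved into $\sym\nabla w$ is $u\,\nabla^2v(t,t)$. This vanishes along the rulings of a saddle. We therefore first bend the graph into a saddle on a thin strip, and then corrugate along its rulings. At the edges of the strip the saddle has to be joined to the original graph. There we use a logarithmic cut-off, and we raise the frequency as the amplitude decreases. The resulting block (Proposition \ref{p:block}) makes the product of deficit and Hessian as small as we please. To exploit this gain, the rest of the stage may lose only a constant factor. We achieve this by an exact reduction of the deficit to rank one (Proposition \ref{p:rank}) and an anisotropic rescaling.

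Several ingredients come from earlier work. The mollification step is that of \cite{CDS}, and the algebra of the perturbations is that of \cite{LP}. The idea of using $\sym\nabla w$ to simplify the deficit is from \cite{CS}, and the removal of oscillatory errors by integration by parts is from \cite{CHI,CHI2}. Our blocks are placed on disjoint strips in the manner of the Mikado flows of \cite{DS}.

Equation \eqref{e:VK} is the small slope approximation of the isometric immersion problem. For two dimensional domains in $\R^3$, the Nash--Kuiper theorem is known to hold in $C^{1,\beta}$ for $\beta<1/7$ by \cite{CDS}, for $\beta<1/5$ by \cite{DIS}, and for $\beta<1/3$ by \cite{CHI2}; see also \cite{In}. Inauen and Lewicka \cite{IL} recently showed that a stage for \eqref{e:VK} which allows an arbitrary symmetric field in place of $\nabla^2v$ yields a stage for isometric immersions. Our stage does not have the form required in \cite{IL}, but their idea applies to it and gives the following.

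\begin{theorem}\label{t:iso}
Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, let $0<\beta\le\beta_0$, and let $g\in C^{0,2\beta}(\bar\Omega,\Sym)$ be positive definite. Let $X^\flat\in C^1(\bar\Omega,\R^3)$ be an immersion with $(\nabla X^\flat)^T\nabla X^\flat<g$ on $\bar\Omega$. Then for every $\eps>0$ there is $X\in C^{1,\beta}(\bar\Omega,\R^3)$ such that
\[
\nabla X^T\nabla X=g,\qquad\|X-X^\flat\|_0\le\eps.
\]
If $X^\flat$ is an embedding, then $X$ can be chosen to be an embedding.
\end{theorem}

We end with two limitations. We have not computed $\beta_0$, and the value which the proof provides is only slightly larger than $1/3$. In particular, we do not approach the exponent $1/2$ suggested by Gromov \cite{Gr} for isometric immersions. Also, as in \cite{LP,CS,CHI}, no boundary values are prescribed.

\section{Preliminaries}\label{s:prelim}

For a matrix $P$ we set $|P|=\max_{i,j}|P_{ij}|$, and for vectors $a\odot b=\frac12(a\otimes b+b\otimes a)$. We write $\|h\|_0$ for the supremum of $|h|$, $\|h\|_k$ for the largest supremum of a partial derivative of order at most $k$, and $[h]_\kappa$ for the H\"older seminorm. The space $C^{k,\kappa}(\bar\Omega)$ consists of the restrictions of functions in $C^{k,\kappa}(\R^2)$, and $C^\infty_b$ denotes the smooth functions with all derivatives bounded.

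We fix a radial mollifier $\varphi\ge0$ supported in the unit ball, and set $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$. The following estimates are standard; see \cite{CDS}.

\begin{lemma}\label{l:moll}
For $k\ge0$ and $0<\kappa\le1$, with constants depending only on $k$ and $\varphi$,
\begin{gather*}
\|\nabla^k(h*\varphi_\ell)\|_0\le C\ell^{-k}\|h\|_0,\qquad
\|h-h*\varphi_\ell\|_0\le\min\{\ell^\kappa[h]_\kappa,\ C\ell^2\|\nabla^2h\|_0\},\\
\big\|\nabla^k\big((hh')*\varphi_\ell-(h*\varphi_\ell)(h'*\varphi_\ell)\big)\big\|_0\le C\ell^{2\kappa-k}[h]_\kappa[h']_\kappa .
\end{gather*}
At a given point, only the values of $h$ and $h'$ on the ball of radius $\ell$ around it are involved.
\end{lemma}

For a symmetric matrix field $H$, a function $u$ and a vector field $w$, let
\[
\M_H(u,w):=\tfrac12\nabla u\otimes\nabla u-uH+\sym\nabla w .
\]
Since $\sym\nabla(u'\nabla u)=\nabla u'\odot\nabla u+u'\nabla^2u$, two successive perturbations combine according to
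\begin{equation}\label{e:compose}
\M_H(u,w)+\M_{H+\nabla^2u}(u',w')=\M_H(u+u',\,w+w'-u'\nabla u).
\end{equation}
We write $F\equiv G$ if $\cc(F-G)=0$ in the sense of distributions. Constant matrices and symmetric gradients are $\equiv0$, so \eqref{e:compose} with $H=0$ gives
\begin{equation}\label{e:add}
\tfrac12\nabla(v+u)\otimes\nabla(v+u)\equiv\tfrac12\nabla v\otimes\nabla v+\M_{\nabla^2v}(u,w)\quad\text{for every }w.
\end{equation}

\section{Reduction to rank one}\label{s:rank}

Here we show that a perturbation of bounded size turns an arbitrary deficit into a multiple of $e_1\otimes e_1$. It is important that no error is left over.

\begin{proposition}\label{p:rank}
For every $K\ge1$ there are a constant $C=C(K)$ and a constant diagonal matrix $B=B(K)$ with the following property. If $H,D\in C^\infty(\R^2,\Sym)$ satisfy $\|H\|_6+\|D\|_6\le K$, then there are smooth $u$, $w$ and $\rho$ on $\R^2$ such that
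\[
D+B-\M_H(u,w)=\rho\,e_1\otimes e_1,\qquad\rho\ge1,\qquad\|u\|_3+\|w\|_3+\|\rho\|_2\le C.
\]
\end{proposition}

\begin{proof}
We first fix an even function $\Gamma_1$ and an odd function $\Gamma_2$ in $C^\infty_c(-\frac14,\frac14)$ such that
\begin{equation}\label{e:Gamma}
\int(\Gamma_1')^2=\int(\Gamma_2')^2=2,\qquad\int t\,\Gamma_1'\Gamma_2'\,dt=0,\qquad J:=\int\Gamma_1\Gamma_2'\ne0 .
\end{equation}
To find them, take any even $\Gamma_1\ne0$. Suppose that, on odd test functions, the functional $\Gamma\mapsto\int\Gamma_1\Gamma'$ were $c$ times the functional $\Gamma\mapsto\int t\,\Gamma_1'\Gamma'$. Then the even function $\Gamma_1-ct\Gamma_1'$ would be constant, hence zero. This is impossible for a nonzero function of compact support. So some odd $\Gamma_2$ annihilates the second functional but not the first, and it remains to normalise.

We work on the strips $S_j=\R\times[j-\frac12,j+\frac12]$, $j\in\Z$. On $S_j$ we write $t=x_2-j$, and $\langle h\rangle(x_1)=\int_{-1/2}^{1/2}h(x_1,j+t)\,dt$. All constants below depend only on $K$.

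Let $\chi\in C_c^\infty(-\frac12,\frac12)$ equal $1$ on $[-\frac14,\frac14]$, and define on $S_j$
\[
u_0=-\chi(t)\int_0^t(t-s)H_{22}(x_1,j+s)\,ds .
\]
Set $H'=H+\nabla^2u_0$ and $D'=D-\M_H(u_0,0)$. Then $\|u_0\|_6+\|H'\|_4+\|D'\|_5\le C$, and $H'_{22}=0$ for $|t|\le\frac14$.

Next, fix $c_2=c_2(K)\ge1+\|D'\|_0$. For functions $r=r_j(x_1)$ and $\vartheta=\vartheta_j(x_1)$ to be chosen, define on $S_j$
\[
u_1=r\big(\cos\vartheta\,\Gamma_1(t)+\sin\vartheta\,\Gamma_2(t)\big),\qquad F=D'+c_2\,e_2\otimes e_2-\M_{H'}(u_1,0).
\]
We have $u_1H'_{22}=0$. By \eqref{e:Gamma} and parity,
\[
\tfrac12\langle(\partial_2u_1)^2\rangle=r^2,\qquad\langle t(\partial_2u_1)^2\rangle=0,\qquad\langle\partial_1u_1\,\partial_2u_1\rangle=-Jr^2\vartheta'.
\]
Consequently the two conditions
\begin{equation}\label{e:moments}
\langle F_{22}\rangle=0,\qquad2\langle F_{12}\rangle+\partial_1\langle tF_{22}\rangle=0
\end{equation}
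are equivalent to $r^2=c_2+\langle D'_{22}\rangle$ and
\[
Jr^2\vartheta'=-2\langle D'_{12}\rangle-\partial_1\langle tD'_{22}\rangle-2r\cos\vartheta\,\langle\Gamma_1H'_{12}\rangle-2r\sin\vartheta\,\langle\Gamma_2H'_{12}\rangle .
\]
The first equation defines $r\ge1$, with $\|r\|_5\le C$. The second is then an ordinary differential equation for $\vartheta$. Its right hand side is bounded in $C^4$ as a function of $(x_1,\vartheta)\in\R^2$. Hence the solution with $\vartheta(0)=0$ is global and satisfies $\|\vartheta'\|_4\le C$. It follows that $\|u_1\|_5+\|F\|_4\le C$.

Finally, define the smooth vector field $\bar w$ on $\R^2$ by
\[
\bar w_2=\int_{1/2}^{x_2}F_{22}(x_1,s)\,ds,\qquad\bar w_1=\int_{1/2}^{x_2}(2F_{12}-\partial_1\bar w_2)(x_1,s)\,ds .
\]
By the first condition in \eqref{e:moments}, $\bar w_2$ vanishes on the boundary of every strip. An integration by parts then gives $\langle\bar w_2\rangle=-\langle tF_{22}\rangle$. By the second condition, $\bar w_1$ also vanishes on the boundary of every strip. So both integrals can be taken over intervals of length at most one, and $\|\bar w_2\|_4+\|\bar w_1\|_3\le C$. By construction,
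\[
F-\sym\nabla\bar w=(F_{11}-\partial_1\bar w_1)\,e_1\otimes e_1 .
\]
Choose $c_1=c_1(K)$ so large that $\rho:=c_1+F_{11}-\partial_1\bar w_1\ge1$. In view of \eqref{e:compose}, the proposition holds with $B=\diag(c_1,c_2)$, $u=u_0+u_1$ and $w=\bar w-u_1\nabla u_0$.
\end{proof}

\section{A corrugation along rulings}\label{s:block}

In this section we treat the model case $H=e_2\otimes e_2$, which is the Hessian of $\frac12y_2^2$. We add to this function a bump $z(y_1)$ with $z''=-1$ on most of its support. There the graph is a saddle, ruled in the direction $(1,-1)$. The next lemma provides a bump for which the deviation $1+z''$ is small after multiplication by $z$.

\begin{lemma}\label{l:bump}
For every $0<\eta\le\frac1{12}$ there is $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ such that $z=\zeta^2$ satisfies
\[
\int z\ge\tfrac12,\qquad|z(1+z'')|\le3\eta .
\]
\end{lemma}

\begin{proof}
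Let $\omega_0$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, with $0\le\omega_0'\le2$. Put $\omega(p)=\omega_0(\frac\eta2\log\frac p\eta)$ for $p>0$ and $\omega(p)=0$ for $p\le0$. Then $\omega$ is smooth, $\omega=1$ on $[\eta,\infty)$, and $0\le p\,\omega'(p)\le\eta$. Define
\[
z_0(s)=\int_0^{p(s)}\omega,\qquad p(s)=\tfrac12(1-s^2).
\]
This function is supported in $[-1,1]$, where $(p-\eta)_+\le z_0\le p$. Hence $z_0\le\frac12$ and $\int z_0\ge\frac23-2\eta\ge\frac12$. On $[-1,1]$ we also have $1+z_0''=1-\omega(p)+s^2\omega'(p)$, so
\[
0\le z_0(1+z_0'')\le p\,(1-\omega(p))+p\,\omega'(p)\le2\eta .
\]
Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and put $\zeta=\chi\sqrt{z_0+\nu}$. Then $z=z_0+\nu\chi^2$, and the claim holds for small $\nu>0$.
\end{proof}

\begin{proposition}\label{p:block}
For every $0<\eta\le\frac1{12}$ there are $N\ge1$ and functions $U\in C^\infty_b(\R^2)$, $W\in C^\infty_b(\R^2,\R^2)$ and $\mu=\mu(y_1)\in C_c^\infty(\R)$, all vanishing for $y_1\notin[1,11]$, such that
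\[
R:=\mu(y_1)\,e_1\otimes e_1-\M_{e_2\otimes e_2}(U,W)
\]
and $U$ satisfy
\begin{equation}\label{e:block}
\int\mu\ge1,\qquad\|\nabla^2U\|_0\le9N,\qquad\|R\|_0\le\frac{26\,\eta}{N}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. The saddle.} Take $z=\zeta^2$ from Lemma \ref{l:bump}, regarded as a function of $y_1$. Let $\xi=e_1+e_2$ and $\mu_0=z+\frac12(z')^2$. Then
\begin{equation}\label{e:saddle}
\mu_0\,e_1\otimes e_1+2z\,e_1\odot e_2-\M_{e_2\otimes e_2}(z,0)=z\,\xi\otimes\xi .
\end{equation}
The new Hessian is
\begin{equation}\label{e:G}
G:=e_2\otimes e_2+\nabla^2z=(1+z'')\,e_1\otimes e_1+(e_2-e_1)\odot\xi .
\end{equation}

\textbf{Step 2. The profile.} Fix an integer $n\ge1$ with $4^{1-n}\|1+z''\|_0\le\eta$. Choose smooth functions $\chi_0,\dots,\chi_n\ge0$ on $[0,1]$ with $\sum\chi_k^2=1$, such that $\chi_k$ is supported in $(2^{-k-1},2^{1-k})$ for $k<n$ and $\chi_n$ is supported in $[0,2^{1-n})$. At each point at most two of them are nonzero. Define
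\[
a_k=\zeta\,\chi_k(\zeta),\qquad\Psi(s,t)=2\sum_{k=0}^n2^{-k}a_k(s)\sin(2^kt).
\]
The function $\Psi$ is smooth, and it is odd and $2\pi$-periodic in $t$. The mean of $\frac12\Psi_t^2$ over a period is $\sum a_k^2=z$.

For every $k$ we have $2^ka_k\le2$. For $k<n$ we have $2^{-k}\le2\zeta$ wherever $a_k\ne0$, and so $2^{-k}a_k\le2z$. Therefore $|\Psi|\le8z+4^{1-n}$, and
\begin{equation}\label{e:Psi}
|\Psi_{tt}|\le8,\qquad|\Psi\,(1+z'')|\le25\,\eta .
\end{equation}

\textbf{Step 3. The corrugation.} Define a scalar function $P$ and a vector function $Q$ by
\[
P(s,t)=\int_0^t\big(z-\tfrac12\Psi_t^2\big)\,dt',\qquad Q(s,t)=\int_0^t\big(\Psi\,(e_2-e_1)-(\Psi_t\Psi_s+P_s)\,e_1\big)\,dt'.
\]
The first integrand is even in $t$ and has mean zero, so $P$ is periodic and odd. The second integrand is then odd, so $Q$ is periodic as well. For $N\ge1$ let
\[
\phi=N^{-1}\Psi,\qquad V=N^{-1}P\,\xi+N^{-2}Q,\qquad\text{evaluated at }(s,t)=(y_1,N\xi\cdot y).
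\]
Since $\nabla\phi=\Psi_t\,\xi+N^{-1}\Psi_s\,e_1$, we find
\begin{align*}
R^+:=z\,\xi\otimes\xi-\M_G(\phi,V)
&=\big(z-\tfrac12\Psi_t^2-P_t\big)\,\xi\otimes\xi\\
&\quad+N^{-1}\big(\Psi G-(\Psi_t\Psi_s+P_s)\,e_1\odot\xi-Q_t\odot\xi\big)\\
&\quad-N^{-2}\big(\tfrac12\Psi_s^2\,e_1\otimes e_1+Q_s\odot e_1\big).
\end{align*}
The first line on the right vanishes. By \eqref{e:G}, the second equals $N^{-1}\Psi(1+z'')\,e_1\otimes e_1$.

Put $U^+=z+\phi$ and $W^+=V-\phi z'e_1$. Then $\nabla^2U^+=N\Psi_{tt}\,\xi\otimes\xi+O(1)$. The functions $z,\Psi,P,Q$ do not depend on $N$, so by \eqref{e:Psi} we can fix $N$ so large that
\[
\|\nabla^2U^+\|_0\le9N,\qquad\|R^+\|_0\le26\,\eta/N .
\]
By \eqref{e:saddle} and \eqref{e:compose},
\[
\mu_0\,e_1\otimes e_1+2z\,e_1\odot e_2-\M_{e_2\otimes e_2}(U^+,W^+)=R^+,
\]
and all these fields vanish for $|y_1|\ge2$.

\textbf{Step 4. Removing the off-diagonal term.} Let $U^-(y)=U^+(y_1,-y_2)$ and $W^-(y)=(W_1^+,-W_2^+)(y_1,-y_2)$. This pair satisfies the last identity with $-2z\,e_1\odot e_2$ in place of $2z\,e_1\odot e_2$, and with an error $R^-$ of the same size. Let $Z$ be the primitive of $2z(\cdot-3)-2z(\cdot-9)$ which is supported in $[1,11]$. Set
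\begin{gather*}
U=U^+(y-3e_1)+U^-(y-9e_1),\qquad\mu=\mu_0(y_1-3)+\mu_0(y_1-9),\\
W=W^+(y-3e_1)+W^-(y-9e_1)-Z(y_1)\,e_2 .
\end{gather*}
The two copies have disjoint supports, and $\sym\nabla(Ze_2)=Z'e_1\odot e_2$. Hence $R=R^+(y-3e_1)+R^-(y-9e_1)$, and \eqref{e:block} follows.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We obtain $v$ as the limit of a sequence $v_q$ with deficits $D_q\to0$. The argument has four steps.

\textbf{Step 1. Formulation.} Suppose that $f\in L^p(\Omega)$. As $\Omega$ is bounded, we may assume that $p=\frac1{1-\beta}\in(1,2)$. Extend $f$ by zero and let $\psi$ be its Newtonian potential, so that $-\Delta\psi=f$. Then $\psi\in W^{2,p}_{loc}\subset C^{0,2\beta}_{loc}$, and \eqref{e:f} holds with $A=\psi\,\Id$. Thus in all cases we may assume \eqref{e:f}, with $A\in C^{0,2\beta}(\R^2,\Sym)$ bounded. It suffices to find $v\in C^{1,\beta}(\R^2)$, close to $v^\flat$ on $\bar\Omega$, such that
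\begin{equation}\label{e:goal}
A-\tfrac12\nabla v\otimes\nabla v\equiv0\quad\text{in }\R^2 .
\end{equation}

\textbf{Step 2. The stage and the parameters.} The iteration is driven by the following proposition, whose proof is given in Section \ref{s:stage}.

\begin{proposition}[Stage]\label{p:stage}
For every $K\ge1$ there are numbers $\tau,\sigma_1,\sigma_2\in(0,\frac15]$ with
\begin{equation}\label{e:gain}
\tau^3=\tfrac12(\sigma_1\sigma_2)^2,
\end{equation}
a constant $C_*$ and a constant diagonal matrix $B$, for which the following holds. If $H,D\in C^\infty(\R^2,\Sym)$ satisfy $\|H\|_6+\|D\|_6\le K$, then there are smooth $u$ and $w$ with $\|u\|_2+\|w\|_2\le C_*$ such that, with $E:=D+B-\M_H(u,w)$,
\begin{equation}\label{e:stage}
\|\partial_{ij}u\|_0+2\le\frac{\tau}{\sigma_i\sigma_j},\qquad\|E_{ij}\|_0\le\frac{\tau^2}{2\sigma_i\sigma_j}\qquad(i,j=1,2).
\end{equation}
\end{proposition}

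Exchanging the two coordinates gives the same statement with $\sigma_1,\sigma_2$ exchanged and with the diagonal entries of $B$ exchanged. We use the first version at even stages and the second at odd stages.

We apply the proposition with an absolute constant $K$. It is determined by $\varphi$ through \eqref{e:K1} and \eqref{e:K2} below. Set
\begin{equation}\label{e:beta0}
\Lambda=\frac1{\sigma_1\sigma_2}\ge25,\qquad\beta_0=\frac13+\frac{\log4}{3\log\Lambda}\in\Big(\frac13,\frac12\Big).
\end{equation}
With these definitions, \eqref{e:gain} reads $\tau^2=\Lambda^{-1-\beta_0}$.

Given $0<\beta\le\beta_0$ and numbers $\delta_0,\ell_0>0$, define
\begin{equation}\label{e:param}
\ell_q=\Lambda^{-q/2}\ell_0,\qquad\delta_q=\Lambda^{-\beta q}\delta_0,\qquad m_q=\delta_q^{1/2}\ell_q .
\end{equation}
Then $m_{q+1}=\Lambda^{-(1+\beta)/2}m_q\ge\tau m_q$. Further, let $L_0=\ell_0\Id$ and
\[
L_{q+1}=L_q\diag(\sigma_1,\sigma_2)\quad(q\text{ even}),\qquad L_{q+1}=L_q\diag(\sigma_2,\sigma_1)\quad(q\text{ odd}).
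\]
For even $q$ we have $L_q=\ell_q\Id$. So for all $q$ the diagonal entries of $L_q$ lie between $\Lambda^{-1/2}\ell_q$ and $\Lambda^{1/2}\ell_q$.

\textbf{Step 3. Iteration.} We construct $v_q\in C^\infty(\R^2)$ and continuous symmetric fields $D_q$ such that
\begin{equation}\label{e:ind}
D_q\equiv A-\tfrac12\nabla v_q\otimes\nabla v_q,\qquad\|L_q\nabla^2v_qL_q\|_0\le m_q,\qquad\|L_qD_qL_q\|_0\le m_q^2 .
\end{equation}
Choose $v_0\in C_c^\infty(\R^2)$ with $|v_0-v^\flat|\le\eps/2$ on $\bar\Omega$. Put $D_0=A-\frac12\nabla v_0\otimes\nabla v_0$ and $\delta_0=1+\|D_0\|_0$. Then take $\ell_0$ so small that
\begin{equation}\label{e:l0}
\ell_0\|\nabla^2v_0\|_0\le\delta_0^{1/2},\qquad\Lambda^2[A]_{2\beta}\,\ell_0^{2\beta}\le\tfrac12\tau^2\delta_0 .
\end{equation}
The first inequality gives \eqref{e:ind} for $q=0$.

Assume that \eqref{e:ind} holds for some $q$. We describe the case of even $q$; the odd case is symmetric. Rescale functions $v$ and matrix fields $F$ by
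\begin{equation}\label{e:scale}
\hat v(y)=m_q^{-1}v(L_qy),\qquad\hat F(y)=m_q^{-2}L_qF(L_qy)L_q .
\end{equation}
This takes $\nabla v\otimes\nabla v$ to $\nabla\hat v\otimes\nabla\hat v$. It multiplies $\cc F$ by a constant, so it preserves the relation $\equiv$. Moreover, $\|\nabla^2\hat v_q\|_0\le1$ and $\|\hat D_q\|_0\le1$. Let
\[
\tilde v=\hat v_q*\varphi,\qquad H=\nabla^2\tilde v,\qquad D=\hat D_q*\varphi+\tfrac12\big((\nabla\hat v_q\otimes\nabla\hat v_q)*\varphi-\nabla\tilde v\otimes\nabla\tilde v\big).
\]
Then $D\equiv\hat A*\varphi-\frac12\nabla\tilde v\otimes\nabla\tilde v$ and $\|H\|_0\le1$. By Lemma \ref{l:moll},
\begin{equation}\label{e:K1}
\|H\|_6+\|D\|_6\le K
\end{equation}
for an absolute constant $K$. Take $u,w,E$ from Proposition \ref{p:stage}, and define $v_{q+1}$ and $D_{q+1}$ through their rescalings \eqref{e:scale}:
\[
\hat v_{q+1}=\tilde v+u,\qquad\hat D_{q+1}=E+\hat A-\hat A*\varphi .
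\]
Since $B\equiv0$, \eqref{e:add} gives $\hat D_{q+1}\equiv\hat A-\frac12\nabla\hat v_{q+1}\otimes\nabla\hat v_{q+1}$. By \eqref{e:param} and \eqref{e:l0},
\begin{equation}\label{e:Aerr}
\|\hat A-\hat A*\varphi\|_0\le m_q^{-2}\Lambda\ell_q^2\,[A]_{2\beta}(\Lambda^{1/2}\ell_q)^{2\beta}\le\Lambda^2[A]_{2\beta}\,\ell_0^{2\beta}\delta_0^{-1}\le\tfrac12\tau^2 .
\end{equation}
Together with \eqref{e:stage}, this yields
\[
\sigma_i\sigma_j\|\partial_{ij}\hat v_{q+1}\|_0\le\tau,\qquad\sigma_i\sigma_j\|(\hat D_{q+1})_{ij}\|_0\le\tau^2 .
\]
Scaling back and using $\tau m_q\le m_{q+1}$, we obtain \eqref{e:ind} for $q+1$. We also have $\|\hat v_{q+1}-\hat v_q\|_1\le C+C_*$, by Lemma \ref{l:moll}.

\textbf{Step 4. Conclusion.} In this step, $C$ depends only on $\beta$ and on absolute constants such as $\Lambda$ and $C_*$. In the original variables we have shown that
\begin{equation}\label{e:incr}
\begin{aligned}
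\|v_{q+1}-v_q\|_0&\le C\delta_q^{1/2}\ell_q,&\qquad\|\nabla v_{q+1}-\nabla v_q\|_0&\le C\delta_q^{1/2},\\
\|\nabla^2v_q\|_0&\le C\delta_q^{1/2}\ell_q^{-1},&\|D_q\|_0&\le C\delta_q .
\end{aligned}
\end{equation}
Hence $v_q$ converges in $C^1(\R^2)$ to a function $v$, and $v$ satisfies \eqref{e:goal}. Moreover, $\|v-v_0\|_0\le C\delta_0^{1/2}\ell_0$, which is at most $\eps/2$ if $\ell_0$ is small enough. Finally, if $\ell_{q+1}<|x-x'|\le\ell_q$, then
\[
|\nabla v(x)-\nabla v(x')|\le2\|\nabla v-\nabla v_q\|_0+C\ell_q\|\nabla^2v_q\|_0\le C\delta_q^{1/2}\le C\delta_0^{1/2}\ell_0^{-\beta}|x-x'|^\beta .
\]
Since $\nabla v$ is bounded, it follows that $v\in C^{1,\beta}(\R^2)$. This proves the theorem. \qed

\begin{remark}\label{r:sharp}
Condition \eqref{e:f} is necessary. Let $v\in C^{1,\beta}(\R^2)$ have compact support, with $0<\beta<\frac12$. Put $f=\Det\nabla^2v$ and $v_\ell=v*\varphi_\ell$. Then $\|\nabla^2v_\ell\|_0\le C\ell^{\beta-1}$, and by Lemma \ref{l:moll}
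\[
f*\varphi_\ell=\det\nabla^2v_\ell-\tfrac12\cc\big((\nabla v\otimes\nabla v)*\varphi_\ell-\nabla v_\ell\otimes\nabla v_\ell\big)=O(\ell^{2\beta-2}).
\]
Thus $f\in B^{2\beta-2}_{\infty,\infty}$; compare \cite[Lemma 2.1]{Pak}, where this is stated for $\beta>\frac12$. The Newtonian potential $\psi$ of $f$ therefore lies in $C^{0,2\beta}_{loc}$, and \eqref{e:f} holds with $A=\psi\,\Id$. So for $\beta\le\beta_0$, the image of $C^{1,\beta}(\bar\Omega)$ under $\Det\nabla^2$ is exactly the set of distributions \eqref{e:f}.
\end{remark}

\section{Proof of Iteration Proposition \ref{p:stage}}\label{s:stage}

Throughout this section, $C$ denotes constants which depend only on $K$. We will choose a parameter $\eta$ for Proposition \ref{p:block}, then a length $d$, and last a frequency $\lambda$. It is essential that $C$ does not depend on any of them. The symbol $O(\lambda^{-1})$ denotes a term bounded by $C'\lambda^{-1}$, where $C'$ may depend on $K$, $\eta$ and $d$, but not on $\lambda$, $H$ or $D$.

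\textbf{Step 1. Reduction and localisation.} Proposition \ref{p:rank} provides $B$, $\bar u$, $\bar w$ and $\rho\ge1$ such that
\begin{equation}\label{e:reduced}
D+B-\M_H(\bar u,\bar w)=\rho\,e_1\otimes e_1,\qquad\|\bar u\|_3+\|\bar w\|_3+\|\rho\|_2+\|\bar H\|_1\le C,
\end{equation}
where $\bar H=H+\nabla^2\bar u$. For $0<\eta\le\frac1{12}$, take $N,U,W,\mu,R$ from Proposition \ref{p:block}, and set
\[
d=\frac{\eta}{N(1+\|U\|_0)},\qquad\bar\mu=\frac1{48}\int\mu\ge\frac1{48}.
\]
For $\alpha\in\Z^2$ let $Q_\alpha=d\alpha+(-d,d)^2$. Choose translates $\chi_\alpha\in C_c^\infty(Q_\alpha)$ of one nonnegative function such that $\sum\chi_\alpha^2=1$. Label the four residue classes of $\alpha$ modulo $2$ by $c(\alpha)\in\{0,1,2,3\}$. Distinct squares with the same label are disjoint. Define
\[
U^\alpha(y)=\sum_{k\in\Z}U\big(y_1-12c(\alpha)-48k,\,y_2\big),
\]
and define $W^\alpha$, $\mu^\alpha$ and $R^\alpha$ in the same way. The translates have disjoint supports, so
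\begin{equation}\label{e:Ralpha}
R^\alpha=\mu^\alpha e_1\otimes e_1-\tfrac12\nabla U^\alpha\otimes\nabla U^\alpha+U^\alpha e_2\otimes e_2-\sym\nabla W^\alpha,
\end{equation}
and the bounds \eqref{e:block} hold for $\nabla^2U^\alpha$ and $R^\alpha$. For different labels, the functions $U^\alpha$ are supported over disjoint sets of values of $y_1$. The function $\mu^\alpha$ is periodic with mean $\bar\mu$, so $\bar\mu-\mu^\alpha$ has a periodic primitive $\Theta^\alpha$ of mean zero.

\textbf{Step 2. Amplitudes and phases.} Let $h_\alpha=\bar H_{22}(d\alpha)$, and choose $s_\alpha\in\{\pm1\}$ with $s_\alpha h_\alpha\ge0$. On $Q_\alpha$ define
\[
b_\alpha=s_\alpha\chi_\alpha\sqrt{\rho/\bar\mu},\qquad\gamma_\alpha=\frac{|h_\alpha|^{1/2}}{(b_\alpha^2+d^2)^{1/4}},\qquad\psi_\alpha(x)=\int_{d\alpha_2}^{x_2}\gamma_\alpha(x_1,s)\,ds .
\]
These functions are smooth, and they are bounded in $C^2(Q_\alpha)$ in terms of $K$, $\eta$ and $d$. Clearly,
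\begin{equation}\label{e:b}
\bar\mu\sum_\alpha b_\alpha^2=\rho,\qquad|b_\alpha|\le C,\qquad|b_\alpha|\gamma_\alpha^2\le|h_\alpha|\le C,\qquad\text{and hence }\ |b_\alpha|\gamma_\alpha\le C .
\end{equation}
Moreover,
\[
0\le b_\alpha h_\alpha-b_\alpha^2\gamma_\alpha^2=|h_\alpha|\,|b_\alpha|\Big(1-\frac{|b_\alpha|}{\sqrt{b_\alpha^2+d^2}}\Big)\le|h_\alpha|\,d .
\]
Since $|\bar H_{22}-h_\alpha|\le Cd$ on $Q_\alpha$, we conclude that
\begin{equation}\label{e:match}
|b_\alpha\bar H_{22}-b_\alpha^2\gamma_\alpha^2|\le Cd .
\end{equation}

\textbf{Step 3. Adding the blocks.} For $\lambda\ge5$ we use the notation
\[
\lambda_1=\lambda^2,\quad\lambda_2=\lambda,\qquad\gamma_{\alpha,1}=1,\quad\gamma_{\alpha,2}=\gamma_\alpha,\qquad Y_\alpha(x)=\big(\lambda^2x_1,\ \lambda\psi_\alpha(x)\big).
\]
Define
\begin{align*}
u'&=\lambda^{-2}\sum_\alpha b_\alpha U^\alpha(Y_\alpha),\\
w_1'&=\lambda^{-2}\sum_\alpha b_\alpha^2\big(W_1^\alpha(Y_\alpha)+\Theta^\alpha(\lambda^2x_1)\big),\qquad
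w_2'=\lambda^{-3}\sum_\alpha b_\alpha^2\gamma_\alpha W_2^\alpha(Y_\alpha).
\end{align*}
Each term is extended by zero outside $Q_\alpha$, so at most four terms of each sum are nonzero at any point. The terms of $u'$ have pairwise disjoint supports. Indeed, for equal labels the squares are disjoint, and for different labels the admissible values of $\lambda^2x_1$ are disjoint.

We have $\partial_1Y_\alpha=(\lambda^2,\lambda\,\partial_1\psi_\alpha)$ and $\partial_2Y_\alpha=(0,\lambda\gamma_\alpha)$. The chain rule therefore gives the following, where all profiles are evaluated at $Y_\alpha$ and $\delta_{ij}$ is the Kronecker symbol:
\begin{align}
\frac{\lambda^2}{\lambda_i}\,\partial_iu'&=\sum_\alpha b_\alpha\gamma_{\alpha,i}\,\partial_iU^\alpha+O(\lambda^{-1}),\label{e:du}\\
\frac{\lambda^2}{\lambda_i\lambda_j}\,\partial_{ij}u'&=\sum_\alpha b_\alpha\gamma_{\alpha,i}\gamma_{\alpha,j}\,\partial_{ij}U^\alpha+O(\lambda^{-1}),\label{e:ddu}\\
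\frac{\lambda^4}{\lambda_i\lambda_j}\,(\sym\nabla w')_{ij}&=\sum_\alpha b_\alpha^2\Big(\gamma_{\alpha,i}\gamma_{\alpha,j}(\sym\nabla W^\alpha)_{ij}+\delta_{i1}\delta_{j1}(\bar\mu-\mu^\alpha)\Big)+O(\lambda^{-1}),\label{e:dw}\\
\frac{\lambda^4}{\lambda_i\lambda_j}\,u'\bar H_{ij}&=\delta_{i2}\delta_{j2}\sum_\alpha b_\alpha\bar H_{22}\,U^\alpha+O(\lambda^{-1}).\label{e:uH}
\end{align}
Let $E=\rho\,e_1\otimes e_1-\M_{\bar H}(u',w')$. The product $\nabla u'\otimes\nabla u'$ contains no cross terms. So \eqref{e:du}, \eqref{e:dw} and \eqref{e:uH}, combined with \eqref{e:Ralpha} and $\bar\mu\sum b_\alpha^2=\rho$, give
\[
\frac{\lambda^4}{\lambda_i\lambda_j}\,E_{ij}=\sum_\alpha b_\alpha^2\gamma_{\alpha,i}\gamma_{\alpha,j}\,R^\alpha_{ij}+\delta_{i2}\delta_{j2}\sum_\alpha\big(b_\alpha\bar H_{22}-b_\alpha^2\gamma_\alpha^2\big)U^\alpha+O(\lambda^{-1}).
\]
The first sum is at most $C\eta/N$, by \eqref{e:block} and \eqref{e:b}. The second is at most $Cd\|U\|_0\le C\eta/N$, by \eqref{e:match}. In the same way, the sum in \eqref{e:ddu} is at most $CN$.

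Now set $u=\bar u+u'$ and $w=\bar w+w'-u'\nabla\bar u$. By \eqref{e:compose} and \eqref{e:reduced}, we have $E=D+B-\M_H(u,w)$. Note also that $\|\nabla^2\bar u\|_0\le C$ and $\lambda_i\lambda_j\ge\lambda^2$. We have thus found a constant $C_0=C_0(K)\ge2$, independent of $\eta$, such that for all $\lambda\ge\lambda_*(K,\eta)$
\begin{equation}\label{e:final}
\|\partial_{ij}u\|_0\le C_0N\,\frac{\lambda_i\lambda_j}{\lambda^2},\qquad\|E_{ij}\|_0\le\frac{C_0\,\eta}{N}\,\frac{\lambda_i\lambda_j}{\lambda^4}.
\end{equation}

\textbf{Step 4. Choice of the constants.} Fix $\eta=1/(8C_0^2)$, and then fix $\lambda\ge\max\{5,\lambda_*(K,\eta)\}$. All parameters now depend only on $K$, so $\|u\|_2+\|w\|_2\le C_*(K)$. Define
\[
\tau=\frac{\eta}{N^2\lambda^2},\qquad\sigma_i=\frac1{\lambda_i}\Big(\frac{\eta}{2C_0N^3}\Big)^{1/2}.
\]
These numbers lie in $(0,\frac15]$, and
\[
\frac{\tau}{\sigma_i\sigma_j}=2C_0N\,\frac{\lambda_i\lambda_j}{\lambda^2},\qquad\frac{\tau^2}{2\sigma_i\sigma_j}=\frac{C_0\,\eta}{N}\,\frac{\lambda_i\lambda_j}{\lambda^4}.
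\]
Hence \eqref{e:final} implies \eqref{e:stage}. Finally,
\[
\frac{\tau^3}{(\sigma_1\sigma_2)^2}=\frac{\eta}{N^2\lambda^2}\,(2C_0N\lambda)^2=4C_0^2\,\eta=\frac12,
\]
which is \eqref{e:gain}. \qed

\section{Proof of Theorem \ref{t:iso}}\label{s:iso}

We keep the parameters $\ell_q,\delta_q,m_q,L_q$ of Section \ref{s:proof}, now with $\delta_0$ small. Following \cite{IL}, we use the fields $u$ and $w$ of the stage as normal and tangential displacements. In this section the constants in $O(\cdot)$ may depend on $g$, $\Omega$ and $\beta$, but not on $\delta_0$, $\ell_0$ or $q$.

\textbf{Step 1. Initial approximation.} Extend $g$ to an element of $C^{0,2\beta}(\R^2)$; it remains positive definite near $\bar\Omega$. Let $B_q=m_q^2L_q^{-1}BL_q^{-1}$, where for odd $q$ the diagonal entries of $B$ are exchanged. These constant matrices do not depend on $\ell_0$, and $B_q=O(\delta_q)$. Put
\[
g_q=g-2\sum_{k\ge q}B_k .
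\]
For small $\delta_0$, the map $X^\flat$ is strictly short for $g_0$.

The Nash--Kuiper theorem \cite{Nash,Kuiper} states that a strictly short immersion (embedding) of a compact Riemannian surface, possibly with boundary, into $\R^3$ is a uniform limit of $C^1$ isometric immersions (embeddings). We apply it to a smooth approximation of $g_0$ and smooth the result. This gives a smooth map $X_0$ on a neighbourhood of $\bar\Omega$ with
\[
|g_0-\nabla X_0^T\nabla X_0|\le\delta_0\ \text{ there},\qquad|X_0-X^\flat|\le\eps/2\ \text{ on }\bar\Omega .
\]
If $X^\flat$ is an embedding of $\bar\Omega$, we can take $X_0$ to be one too.

Let $\Omega_q$ be the open neighbourhood of $\bar\Omega$ of radius $4\Lambda^{1/2}\sum_{k\ge q}\ell_k$. We construct smooth maps $X_q:\Omega_q\to\R^3$ such that, with $D_q=\frac12(g_q-\nabla X_q^T\nabla X_q)$,
\begin{equation}\label{e:ind2}
|L_q\nabla^2X_qL_q|\le m_q,\qquad|L_qD_qL_q|\le m_q^2\qquad\text{on }\Omega_q .
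\end{equation}
Here the entries of $\nabla^2X_q$ are vectors, measured by their length. For $q=0$, \eqref{e:ind2} holds if $\ell_0$ is small. We also require the second inequality in \eqref{e:l0}, with $g$ in place of $A$.

\textbf{Step 2. Iteration.} Assume \eqref{e:ind2}, say for even $q$, and rescale by \eqref{e:scale}. Then $|\nabla^2\hat X_q|\le1$ and $|\hat D_q|\le1$ on the $4$-neighbourhood of the set $\Omega':=L_q^{-1}\Omega_{q+1}$. On the $3$-neighbourhood define
\[
\tilde X=\hat X_q*\varphi,\qquad n=\frac{\partial_1\tilde X\times\partial_2\tilde X}{|\partial_1\tilde X\times\partial_2\tilde X|},\qquad T=\nabla\tilde X\,(\nabla\tilde X^T\nabla\tilde X)^{-1}.
\]
We have $\nabla X_q^T\nabla X_q=g+O(\delta_0)$ and $\nabla\tilde X=\nabla\hat X_q+O(1)$. So for small $\delta_0$, both singular values of $\nabla\tilde X$ are comparable to $\delta_q^{-1/2}$. The fields $n$ and $T$ are smooth functions of $\nabla\tilde X$, homogeneous of degree $0$ and $-1$ respectively. Since $\|\nabla^2\tilde X\|_6$ is bounded by an absolute constant, it follows that
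\begin{equation}\label{e:nT}
\|\nabla n\|_5+\|T\|_2=O(\delta_q^{1/2}).
\end{equation}
Let $\chi$ be the convolution of $\varphi$ with the indicator function of the $1$-neighbourhood of $\Omega'$, so that $\chi=1$ on $\Omega'$. Define on $\R^2$
\[
H_{ij}=\chi\,\partial_{ij}\tilde X\cdot n,\qquad D=\tfrac12\chi\,\big(\hat g_q*\varphi-\nabla\tilde X^T\nabla\tilde X\big).
\]
As in Section \ref{s:proof}, $D$ is $\chi$ times the sum of $\hat D_q*\varphi$ and a commutator. Take $\delta_0$ so small that $\|\nabla n\|_5\le1$. Then Lemma \ref{l:moll} gives
\begin{equation}\label{e:K2}
\|H\|_6+\|D\|_6\le K
\end{equation}
for an absolute constant $K$. With $u,w,E$ from Proposition \ref{p:stage}, we set
\[
\hat X_{q+1}=\tilde X+un+Tw\quad\text{on }\Omega'.
\]
Since $\partial_i\tilde X\cdot n=0$ and $\partial_i\tilde X\cdot Tw=w_i$, we have
\[
\partial_i\tilde X\cdot\partial_j(un+Tw)=-uH_{ij}+\partial_jw_i-\partial_{ij}\tilde X\cdot Tw .
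\]
Using \eqref{e:nT} and $\|u\|_2+\|w\|_2\le C_*$, we obtain
\begin{align*}
\tfrac12\nabla\hat X_{q+1}^T\nabla\hat X_{q+1}&=\tfrac12\nabla\tilde X^T\nabla\tilde X+\M_H(u,w)+O(\delta_q^{1/2}),\\
\partial_{ij}\hat X_{q+1}&=\partial_{ij}\tilde X+\partial_{ij}u\;n+O(\delta_q^{1/2}).
\end{align*}
Because $\hat g_{q+1}=\hat g_q+2B$, the first identity says that
\[
\hat D_{q+1}=E+\tfrac12(\hat g-\hat g*\varphi)+O(\delta_q^{1/2}).
\]
The middle term is at most $\tau^2/4$, as in \eqref{e:Aerr}. For small $\delta_0$, the two terms $O(\delta_q^{1/2})$ are at most $\tau^2/4$ as well. Hence \eqref{e:stage} gives
\[
\sigma_i\sigma_j|\partial_{ij}\hat X_{q+1}|\le\tau,\qquad\sigma_i\sigma_j|(\hat D_{q+1})_{ij}|\le\tau^2,
\]
and \eqref{e:ind2} follows for $q+1$.

\textbf{Step 3. Conclusion.} The bounds \eqref{e:incr} hold for $X_q$ on $\Omega_{q+1}$. This set contains every segment of length at most $\ell_q$ starting in $\bar\Omega$. As in Section \ref{s:proof}, the maps $X_q$ therefore converge in $C^1(\bar\Omega)$ to a map $X\in C^{1,\beta}(\bar\Omega,\R^3)$. It satisfies $\nabla X^T\nabla X=g$, and
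\[
\|X-X_0\|_0=O(\delta_0^{1/2}\ell_0),\qquad\|\nabla X-\nabla X_0\|_0=O(\delta_0^{1/2}).
\]
For small $\ell_0$, the first bound gives $\|X-X^\flat\|_0\le\eps$.

Suppose finally that $X_0$ is an embedding. There are $c>0$, depending only on $g$, and $r_0>0$, depending on $X_0$ but not on $\ell_0$, such that $|X_0(x)-X_0(x')|\ge c|x-x'|$ whenever $|x-x'|\le r_0$. For small $\delta_0$, the second bound above shows that $X$ separates such pairs of distinct points. For small $\ell_0$, the first bound shows that $X$ separates all pairs with $|x-x'|\ge r_0$. So $X$ is an embedding. \qed

\end{document}
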